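# Extremal rotation numbers of free group actions on the circle are rational

Claude

*Autonomous unpublished manuscript*

**Abstract.** Calegari and Walker conjectured that the largest translation number of a word in circle homeomorphisms with prescribed rational translation numbers is rational. We prove this for all words. In fact, unless the word is conjugate to a power of a generator, the maximum is rational for all real values of the prescribed numbers. We also prove their Slippery Conjecture and disprove its refined form.

## 1. Introduction

Let $G$ be the group of increasing homeomorphisms of $\mathbb R$ that commute with $x\mapsto x+1$, and let $\tau:G\to\mathbb R$ be the translation number. Let $F$ be the free group on a finite set $\mathcal A$. For $w\in F$ and $\mathbf r=(r_a)\in\mathbb R^{\mathcal A}$, put
$$R(w,\mathbf r)=\sup\{\tau(\rho(w)) : \rho\in\operatorname{Hom}(F,G),\ \tau(\rho(a))=r_a\text{ for all }a\in\mathcal A\}.$$
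Actions by translations give the *linear value* $h_w(\mathbf r)=\sum_a h_a(w)r_a$, where $h_a(w)$ is the exponent sum of $a$ in $w$.

For $\mathcal A=\{a,b\}$ we write $R(w,r,s)$. Following [CW], $R(w,r-,s-)$ denotes the supremum over actions in which $a$ and $b$ are conjugate to the translations by $r$ and $s$. If $w$ is *positive* (contains no inverse letters), then $R(w,\cdot,\cdot)$ is nondecreasing, and $R(w,r-,s-)$ is its limit from below [CW]. The point $(r,s)$ is then called *slippery* if $R(w,r',s')<R(w,r-,s-)$ for all $r'<r$ and $s'<s$.

We consider the following conjectures of Calegari and Walker [CW, §§3–4].

* **Rationality Conjectures.** For arbitrary $w$ and rational $r,s$, the numbers $R(w,r,s)$ and $R(w,r-,s-)$ are rational.
* **Slippery Conjecture.** If $w$ is positive and $(r,s)$ is slippery, then $R(w,r-,s-)=h_w(r,s)$.
* **Refined Slippery Conjecture.** If $w=a^{\alpha_1}b^{\beta_1}\cdots a^{\alpha_m}b^{\beta_m}$ is positive and $R(w,r,s)=p/q$ in lowest terms, then $R(w,r,s)-h_w(r,s)\le m/q$.

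### Previous results

The case $w=ab$ was solved by Jankins–Neumann [JN] and Naimi [N], completing the classification of taut foliations of Seifert fibered spaces.

Calegari and Walker proved that $R(w,r,s)$ is rational for rational $r,s$ when $w$ is positive, and more generally when $w$ omits one of $a^{-1},b^{-1}$. For arbitrary words they proposed a perturbation problem, the *interval game*. They won it for generic $C^1$ data, but showed that some instances cannot be won.

Gordenko [Go] and Chowdhury [C] proved self-similarity results for $ab$ and for the fringes of positive words, respectively. Recently Massoni and Zung [MZ] used contact geometry to prove analogous rationality results for boundary slopes of foliations transverse to a flow. They note that, apart from $w=ab$, the problem above does not appear to belong to their setting.

### New results

**Theorem 1.** If $w\in F$ is not conjugate to a power of a generator, then $R(w,\mathbf r)\in\mathbb Q$ for every $\mathbf r\in\mathbb R^{\mathcal A}$.

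**Theorem 2.** Let $w\in F$. For each $a\in\mathcal A$, let $\mathcal C_a\subset\tau^{-1}(r_a)$ be a nonempty union of conjugacy classes of $G$. Then
$$\sup\{\tau(\rho(w)):\rho(a)\in\mathcal C_a\text{ for all }a\}$$
either equals $h_w(\mathbf r)$, or is rational and attained. In particular, both Rationality Conjectures hold.

**Theorem 3.** The Slippery Conjecture holds.

**Theorem 4.** The Refined Slippery Conjecture is false. For $w=(ba)^{28}(ba^{11})^5$, which has $m=33$,
$$R(w,\tfrac1{12},\tfrac13)=\tfrac{69}{2},\qquad R(w,\tfrac1{12},\tfrac13)-h_w(\tfrac1{12},\tfrac13)=\tfrac{199}{12}>\tfrac{33}2 .$$
Moreover, for every $q\ge2$ and $\epsilon>0$ there are a positive word $w$ and rationals $r,s$ such that $R(w,r,s)$ has denominator $q$ and $R(w,r,s)-h_w(r,s)>(1-\epsilon)m$.

Theorems 1–3 come from one perturbation result. Its proof uses compactness and gives no bound on denominators.

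**Theorem 5.** Let $\rho_j\in\operatorname{Hom}(F,G)$ satisfy $\tau(\rho_j(a))\to r_a$ for all $a$, and $\tau(\rho_j(w))\to\theta\ne h_w(\mathbf r)$. Then there is a rational number $p/q\ge\theta$ with the following property. For infinitely many $j$, one can replace the image under $\rho_j$ of one generator by a conjugate so that the new action $\rho_j'$ satisfies $\tau(\rho_j'(w))\ge p/q$.

### Method

Golenishcheva-Kutuzova, Gorodetski, Kleptsyn and Volk [GGKV] recover a semigroup action from its translation numbers. They measure the circle with a stationary measure and insert into words test maps whose effect on $\tau$ can be read off. They choose the remaining data at random, so that harmful coincidences have vanishing probability.

In a loose analogy, we insert a test map to change a translation number rather than to read it. Our coordinates come from almost invariant measures of the cyclic permutations of $w$. The test map is a conjugator $\phi$ of small support. The difficulty is that $\phi^{-1}$ also occurs in the word and may undo what $\phi$ gains. We overcome this with a moving repeller in one case (§5) and a random target orbit in the other (§6). The general plan of perturbing an extremal action is that of [CW].

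We use the following standard facts. The function $\tau$ is continuous and conjugacy invariant, and $|f^n(x)-x-n\tau(f)|\le1$. If $f^q(x)\ge x+p$ for some $x$, then $\tau(f)\ge p/q$. Finally, $\tau(f)=\int(f-\mathrm{id})\,d\mu$ for every $f$-invariant probability measure $\mu$ on $\mathbb R/\mathbb Z$.

## 2. Theorem 5 from a closing lemma

The following proposition is proved in §§4–6.

**Proposition 6.** Let $\theta\in\mathbb R$ and $n\ge1$. For $\nu\in\mathbb Z$, let $\varepsilon_\nu=\pm1$, and let $H_\nu:\mathbb R\to\mathbb R$ be continuous and nondecreasing, with
$$H_\nu(t+1)=H_\nu(t)+1,\qquad H_{\nu+n}=H_\nu-\theta,\qquad \varepsilon_{\nu+n}=\varepsilon_\nu .$$
Suppose that $H_1,\dots,H_n$ are differentiable at a point $t_*$ and that $\sum_{i=1}^n\varepsilon_iH_i'(t_*)\neq0$. Then there are $\phi\in G$, integers $p$ and $q\ge 1$ with $p/q\ge\theta$, and real numbers $t_\nu$ such that, for all $\nu$,
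$$t_{\nu+qn}=t_\nu+p,\qquad H_{\nu+1}(t_{\nu+1})<H_\nu(\phi^{\varepsilon_\nu}t_\nu).\tag{1}$$

**Proof of Theorem 5.** Write $w=x_N\cdots x_1$ as a product of generators and their inverses. Put $f_i=\rho_j(x_i)$ and $W=\rho_j(w)$, suppressing $j$ from the notation. Using Herman's averaging trick [H], define elements of $G$ by
$$J_1=\frac1j\sum_{k=0}^{j-1}\bigl(W^k-W^k(0)\bigr),\qquad J_{i+1}=J_i\circ f_i^{-1}\quad(1\le i\le N).$$
Since $J_1\circ W-J_1=(W^j-\mathrm{id})/j$, we have
$$J_1-J_{N+1}\to\theta\quad\text{uniformly as }j\to\infty.\tag{2}$$
The functions $J_i-\mathrm{id}$ are bounded uniformly in $j$.

Let $P=\frac1{N+1}\sum_iJ_i\in G$. Replace $\rho_j$ by $P\rho_jP^{-1}$ and $J_i$ by $J_i\circ P^{-1}$. This preserves (2), the relations $J_i=J_{i+1}\circ f_i$, and the uniform boundedness. Now the increasing functions $J_i$ have sum $(N+1)\,\mathrm{id}$, so each is $(N+1)$-Lipschitz. Passing to a subsequence, we may assume that $J_i$ converges uniformly to a Lipschitz function $J_i^\infty$.

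For $a\in\mathcal A$ consider the periodic function
$$D_a=\sum_{i:\,x_i=a^{\pm1}}(J_i-J_{i+1}),$$
and let $D_a^\infty$ be its limit. Let $\mu$ be a $\rho_j(a)$-invariant probability measure. Each summand equals
$$(f_i-\mathrm{id})+(J_{i+1}-\mathrm{id})\circ f_i-(J_{i+1}-\mathrm{id}),$$
so its $\mu$-integral is $\tau(f_i)$. Hence $\int D_a\,d\mu=h_a(w)\tau(\rho_j(a))$. Thus, if $D_a^\infty$ is constant, its value is $h_a(w)r_a$.

By (2), $\sum_aD_a^\infty=\theta\ne h_w(\mathbf r)$. So some $D_a^\infty$ is nonconstant. Since the $J_i^\infty$ are Lipschitz, there is a point $t_*$ at which they are all differentiable and $(D_a^\infty)'(t_*)\ne0$.

Let $i_1<\dots<i_m$ be the positions of $a^{\pm1}$ in $w$, and put $n=2m$. For $1\le c\le m$ set
$$H_{2c-1}=J^\infty_{i_c},\quad\varepsilon_{2c-1}=1,\qquad H_{2c}=J^\infty_{i_c+1},\quad\varepsilon_{2c}=-1.$$
Extend these to all $\nu\in\mathbb Z$ as in Proposition 6. Since $\sum_{i=1}^n\varepsilon_iH_i=D_a^\infty$, the proposition gives $\phi$, $p/q$ and $(t_\nu)$.

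Let $g_{2c-1}=f_{i_c}$. Let $g_{2c}$ be the composition of the $f_i$ lying strictly between position $i_c$ and the cyclically next occurrence of $a^{\pm1}$. Extend $g_\nu$ periodically. By $J_i=J_{i+1}\circ f_i$ and (2), we have $H_{\nu+1}\circ g_\nu\to H_\nu$ uniformly as $j\to\infty$.

For large $j$, (1) therefore gives $H_{\nu+1}(t_{\nu+1})<H_{\nu+1}(g_\nu\phi^{\varepsilon_\nu}t_\nu)$ for $1\le\nu\le qn$. Hence $t_{\nu+1}<g_\nu\phi^{\varepsilon_\nu}t_\nu$, and so
$$(g_n\phi^{\varepsilon_n}\cdots g_1\phi^{\varepsilon_1})^q(t_1)>t_1+p .$$
The map in parentheses is conjugate to $\rho_j'(w)$, where $\rho_j'(a)=\phi^{-1}\rho_j(a)\phi$ and the other generators are unchanged. ∎

## 3. Proofs of Theorems 1–3

**Proof of Theorem 2.** The supremum $\theta$ is finite, because the generators have bounded displacement. If $\theta\ne h_w(\mathbf r)$, apply Theorem 5 to a maximizing sequence. The action $\rho_j'$ satisfies the same constraints, so $\theta\ge\tau(\rho_j'(w))\ge p/q\ge\theta$. ∎

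**Proof of Theorem 3.** Suppose that $\theta=R(w,r-,s-)\ne h_w(r,s)$. Choose actions $\rho_j$ in which $a,b$ have translation numbers $r-1/j$, $s-1/j$ and $\tau(\rho_j(w))\to\theta$. Theorem 5 gives $R(w,r-1/j,s-1/j)\ge\theta$ for some $j$. So $(r,s)$ is not slippery. ∎

**Proof of Theorem 1.** By Theorem 2, it suffices to show that $R(w,\mathbf r)>h_w(\mathbf r)$ whenever $h_w(\mathbf r)$ is irrational.

*Covers.* Suppose that $Q\mathbf r=\mathbf P+\mathbf r'$, with $Q\ge1$ and $\mathbf P$ integral, and that the generators have translation numbers $\mathbf r'$ under $\rho$. Define $\hat\rho(a)(x)=(\rho(a)(Qx)+P_a)/Q$. Under $\hat\rho$ the generators have translation numbers $\mathbf r$, and
$$\tau(\hat\rho(w))-h_w(\mathbf r)=\bigl(\tau(\rho(w))-h_w(\mathbf r')\bigr)/Q.\tag{3}$$

*Ping-pong.* After conjugation, $w=a_m^{e_m}\cdots a_1^{e_1}$ with $m\ge2$, all $e_i\neq0$, and cyclically consecutive generators $a_i$ distinct. Fix signs $\sigma\in\{\pm1\}^{\mathcal A}$ and disjoint closed arcs $I_a$ of the circle. Choose $f_a\in G$ with $\sigma_a(f_a-\mathrm{id})\ge0$ whose fixed points are exactly the lifts of one interior point of $I_a$.

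After replacing $f_a$ by a high power, every nonzero power of $f_a$ maps each of the other arcs into the interior of $I_a$. Then $w$ maps $I_{a_m}$ into its own interior. This persists for nearby actions, so for all of them the translation number of $w$ is the same integer $N_\sigma$.

Now replace $f_a$ by $f_a+\sigma_at_a$ with small $t_a\ge0$. By continuity of $\tau$, every sufficiently small $\mathbf r'$ in the closed orthant $\{\sigma_ar_a'\ge0\}$ is realized by an action with $\tau(w)=N_\sigma$. Reversing orientation realizes $-\mathbf r'$ with $\tau(w)=-N_\sigma$.

*Conclusion.* By Dirichlet's theorem, choose $Q$ so that $Q\mathbf r$ is congruent modulo $\mathbb Z^{\mathcal A}$ to a vector $\mathbf r'$ that is small enough for every $\sigma$. Let $\sigma$ be an orthant containing $\mathbf r'$. The number $h_w(\mathbf r')$ is irrational, so it differs from $N_\sigma$. If $N_\sigma>h_w(\mathbf r')$, then (3) finishes the proof.

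Otherwise, choose an integer $L\ge2$ with $L\mathbf r'\equiv\xi$ modulo $\mathbb Z^{\mathcal A}$, where $\xi$ is very small. Note that $\xi_a=0$ whenever $r_a'=0$. So $\mathbf r''=\mathbf r'-\xi$ is a small vector in the same orthant, and $-N_\sigma>h_w(-\mathbf r'')$. Since $(L-1)Q\mathbf r\equiv-\mathbf r''$, formula (3) again finishes the proof. ∎

## 4. Proposition 6: reduction to an affine model

We may assume that $t_*=0$. We are also free to subtract a common constant from all the $H_\nu$. Put $\lambda_\nu=H_\nu'(0)\ge0$, so that
$$\sum_{i=1}^n\varepsilon_i\lambda_i\ne0.\tag{4}$$

### Runs

A *run* for a list of maps $K_1,\dots,K_m:\mathbb R\to\mathbb R$ is a sequence of *phases* $e_0,\dots,e_m$ with $e_j\le K_j(e_{j-1})$. Its *gain* is $e_m-e_0$. It is *strict* if all the inequalities are strict.

**Lemma 7.** Suppose that continuous maps $K_1,\dots,K_m$ have a run with gain $>g$ in the interior of a compact interval $E$. Then there is $\epsilon>0$ with the following property. Change each $K_j$ by at most $\epsilon$ on $E$, not necessarily continuously, and insert any finite number of maps that are the identity on $E$. The new list has a strict run in the interior of $E$ with gain $>g$.

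*Proof.* Lowering $e_j$ by $\eta_j$, where $0=\eta_0\ll\eta_1\ll\dots\ll\eta_m\ll1$, makes the run strict. Choose $\epsilon$ so that $K_j>e_j+\epsilon$ on $[e_{j-1}-\epsilon,e_{j-1}]$, all $e_j-\epsilon$ are interior to $E$, and $e_m-e_0>g+\epsilon$. In the new list, start at $e_0$ and use the phase $e_j$ immediately after the modified $K_j$. Along each string of inserted maps, lower the phase by positive amounts with sum less than $\epsilon$. ∎

### Rescaling

Let $\psi$ be an increasing homeomorphism of $\mathbb R$ with compact support. For large $N$ define $\phi\in G$ by
$$\phi(z+u/N)=z+\psi(u)/N\qquad(z\in\mathbb Z,\ |u|\le N/2).$$
Let $t_\nu(e)$ be the least solution of $NH_\nu(t)=e$, and put
$$T_\nu(e)=NH_\nu\bigl(\phi^{\varepsilon_\nu}t_\nu(e)\bigr).$$

To obtain (1), it suffices to find

> $(*)$ a strict run with gain $>N(p-q\theta)$ for $qn$ consecutive maps $T_{\nu_0},\dots,T_{\nu_0+qn-1}$.

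Indeed, take $t_\nu=t_\nu(e)$, where $e$ is the phase just before $T_\nu$, and extend by $t_{\nu+qn}=t_\nu+p$. The inequality at the last step holds because $NH_{\nu_0+qn}(t_{\nu_0}+p)=e_0+N(p-q\theta)$.

As $N\to\infty$, differentiability gives
$$NH_\nu(z+u/N)=NH_\nu(z)+\lambda_\nu u+o(1),$$
locally uniformly in $u$ and uniformly in $\nu,z\in\mathbb Z$. Since $H_\nu$ is monotone, this has two consequences for any compact interval $E$.

**(R1)** There is $C$ such that, for large $N$, the map $T_\nu$ is the identity on $E$ unless $|NH_\nu(z)|\le C$ for some $z\in\mathbb Z$.

**(R2)** Let $\nu\equiv i\pmod n$ and $z\in\mathbb Z$ depend on $N$, with $NH_\nu(z)\to b$. If $\lambda_i>0$, then $T_\nu\to L\psi^{\varepsilon_i}L^{-1}$ uniformly on $E$, where $L(u)=\lambda_iu+b$. If $\lambda_i=0$, then $T_\nu\to\mathrm{id}$ uniformly on $E$.

### Rational $\theta$

Let $\theta=p/q$. Group the indices $1\le\nu\le qn$ by the value of $H_\nu(0)$ modulo $1$. By (4), some group $S$ has $\Sigma=\sum_{\nu\in S}\varepsilon_\nu\lambda_\nu\ne0$. Subtracting a constant, assume that $H_\nu(0)\in\mathbb Z$ exactly for the indices in $S$.

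Take $\psi(u)=u+\eta$ on $[-1,1]$, with $|\eta|$ small and $\eta\Sigma>0$. By (R1) and (R2), the maps $T_1,\dots,T_{qn}$ converge to continuous maps whose composition sends $0$ to $\eta\Sigma>0$. Lemma 7 gives $(*)$.

### Irrational $\theta$

Let $p/q$ run through the continued fraction convergents above $\theta$, and take $N=q$. Then $0<q(p-q\theta)<1$, so a gain greater than $1$ suffices in $(*)$.

Put $c_i=H_i(0)$, and let $\bar p$ be an inverse of $p$ modulo $q$. For $1\le i\le n$ and $k,z\in\mathbb Z$,
$$qH_{nk+i}(z)=\{qc_i\}-l+k(p-q\theta),\qquad\text{where } l=kp-qz-\lfloor qc_i\rfloor .\tag{5}$$
Pass to a subsequence along which the fractional parts $\{qc_i\}$ converge and $q(p-q\theta)\to\Delta$. We also arrange that, in $\mathbb R/\mathbb Z$,
$$\bar p/q\to\beta,\qquad \bar p\lfloor qc_i\rfloor/q\to\beta_i .$$

Choose $s_*\in[0,1)$ not congruent to any $\beta_i+l\beta$ with $l\in\mathbb Z$. In $(*)$ we use the indices $\nu=nk+i$ with $s_*q\le k<s_*q+q$.

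For each pair $v=(i,l)$ there is exactly one $k=k_q(v)$ in this range with $k\equiv\bar p(l+\lfloor qc_i\rfloor)\pmod q$. Put $\nu_q(v)=nk_q(v)+i$. Then
$$k_q(v)/q-s_*\to s_v\in(0,1),\qquad s_{(i,l)}\equiv s_{(i,0)}+l\beta\pmod 1,$$
and the quantity (5) tends to
$$b_v=d_i-l+\Delta s_v$$
for suitable constants $d_i$. Passing to a diagonal subsequence, we may assume that the order of $\nu_q(v)$ and $\nu_q(v')$ is eventually constant for all $v\neq v'$. This defines a total order $\prec$, and $s_v<s_{v'}$ implies $v\prec v'$.

Call $v=(i,l)$ a *visit* if $\lambda_i>0$. It has *type* $i$, *speed* $\lambda_v=\lambda_i$, *sign* $\varepsilon_v=\varepsilon_i$ and *time* $s_v$. Put
$$L_v(u)=\lambda_vu+b_v,\qquad K_v=L_v\psi^{\varepsilon_v}L_v^{-1}.$$
Only finitely many $K_v$ differ from the identity on a given compact interval. By (5), (R1), (R2) and Lemma 7, it remains to prove the following.

**Claim.** There are $\psi$ and a compact interval $E$ such that the maps $K_v$, listed in the order $\prec$, have a run in the interior of $E$ with gain $>1$. Maps that are the identity on $E$ may be omitted from the list.

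## 5. The Claim for rational $\beta$

Choose an integer $D\ge1$ with $D\beta=0$ in $\mathbb R/\mathbb Z$. Replacing $l$ by $l+D$ preserves $s_v$ and lowers $b_v$ by $D$.

### Blocks

Write $D\bar p\equiv\omega_q\pmod q$ with $\omega_q=o(q)$. For $q>D$ we have $\omega_q\ne0$. Pass to a subsequence along which $\omega_q$ has constant sign $\varsigma$ and all the limits
$$\ell(v,v')=\lim_q\frac{D\,(\nu_q(v')-\nu_q(v))}{n|\omega_q|}\in[-\infty,\infty]$$
exist. If $\ell(v,v')>0$, then $v\prec v'$. Since $0<s_v<1$, we have $k_q(i,l+D)=k_q(i,l)+\omega_q$ for large $q$. Hence, for $h,h'\in D\mathbb Z$,
$$\ell\bigl((i,l+h),(i',l'+h')\bigr)=\ell\bigl((i,l),(i',l')\bigr)+\varsigma(h'-h).\tag{6}$$

Put two visits in the same *block* if they have the same speed and $\ell(v,v')$ is finite. This is an equivalence relation. Each block $B$ is invariant under $l\mapsto l\pm D$, so there are at most $nD$ blocks.

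Let $\lambda_B$ be the speed of $B$, and define the $D$-periodic function
$$m_B(b)=\sum_{v\in B,\ b_v=b}\varepsilon_v .$$
Call $B$ *active* if $m_B\not\equiv0$. Some block is active, because
$$\sum_B\lambda_B\sum_{0\le b<D}m_B(b)=D\sum_i\varepsilon_i\lambda_i\ne0 .$$

### An ideal run

Let $\lambda_-$ and $\lambda_+$ be the least and greatest speeds of visits. Choose $\eta>0$ so that distinct values of $b_v$ differ by more than $6\eta\lambda_+$. Choose $M$ with $\lambda_-M\eta>nD^2+1$.

Let $\chi$ be an increasing homeomorphism supported in $[-3\eta,3\eta]$ with $\chi(\pm\eta)=\pm2\eta$. Every nonzero power of $\chi$ moves some point forward by at least $\eta$:
$$\chi^m(y_m)\ge y_m+\eta,\qquad\text{where } y_m=\eta\text{ for }m>0\text{ and }y_m=-2\eta\text{ for }m<0.\tag{7}$$
For $0\le j<M$ put $\chi_j(u)=\chi(u-j\eta)+j\eta$. These maps are supported in $Y=[-3\eta,(M+3)\eta]$.

Let $Z=nD\bigl(D+\lambda_+(M+6)\eta\bigr)+1$ and $E=[-Z,Z]$. Let $V$ be the finite set of visits for which $L_v(Y)$ meets $[-Z-1,Z+1]$.

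An *ideal list* consists of the maps $L_v\chi_j^{\varepsilon_v}L_v^{-1}$, for $v\in V$ and $0\le j<M$, arranged as follows. The blocks come one after another, in any order. Within each block come the *stages* $j=0,\dots,M-1$, in this order. Within a stage the order is arbitrary.

*Every ideal list has a run in the interior of $E$ with gain $>1$.* To see this, note that within a stage, maps with different $b_v$ have disjoint supports. The maps with $b_v=b$ compose to $L\chi_j^{m_B(b)}L^{-1}$, where $L(u)=\lambda_Bu+b$. So an inactive block leaves the phase unchanged.

Start at phase $0$. On reaching an active block $B$, lower the phase by at most $D$ to a value $\lambda_By_m+b$ with $m=m_B(b)\ne0$. (If $B$ is the first block, start at this lower value.) By (7), stage $j$ can take the phase from $\lambda_B(y_m+j\eta)+b$ to $\lambda_B(y_m+(j+1)\eta)+b$. So the block raises the phase by $\lambda_BM\eta$.

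The total gain is at least $\lambda_-M\eta-nD^2>1$. All phases stay in the interior of $E$, so the visits used do belong to $V$.

### Realizing an ideal list

Let $0<\epsilon<1$ be small. By recurrence of linear flows on tori, there are arbitrarily large real numbers $x$ such that every $\lambda_ix$ is within $\epsilon/M$ of $D\mathbb Z$. Choose such a number $S$ large, and then such a number $U$ much larger.

Put $u_j=U+\varsigma jS$, and choose $h_{ij}\in D\mathbb Z$ with $|\lambda_iu_j-h_{ij}|\le\epsilon$. Define
$$\psi(u_j+u)=u_j+\chi_j(u)\qquad(u\in Y,\ 0\le j<M),$$
and let $\psi$ be the identity elsewhere.

For $v=(i,l)$ write $v[j]=(i,l+h_{ij})$. Then $|L_{v[j]}(u_j+u)-L_v(u)|\le\epsilon$ for all $u$. So every visit that acts nontrivially on $E$ has the form $v[j]$ with $v\in V$. For large $S$ these visits are distinct, and $L_{v[j]}^{-1}(E)$ misses $u_{j'}+Y$ for $j'\ne j$. Consequently, on $E$ the map $K_{v[j]}$ is as close as we wish to $L_v\chi_j^{\varepsilon_v}L_v^{-1}$, provided that $\epsilon$ is small.

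By (6),
$$\ell(v[j],v'[j'])=\ell(v,v')+\varsigma(\lambda_{v'}-\lambda_v)U+(\lambda_{v'}j'-\lambda_vj)S+O(1).$$
If $v,v'\in V$ lie in the same block and $j<j'$, this is positive, because $S$ is large. If they lie in different blocks, then either $\ell(v,v')$ is infinite or the term in $U$ dominates. In both cases the sign depends only on the two blocks.

Thus $\prec$ orders the visits $v[j]$ as in an ideal list. There are finitely many ideal lists, so Lemma 7 proves the Claim when $\epsilon$ is small enough. ∎

## 6. The Claim for irrational $\beta$

### Packets

Call two visits *twins* if they have the same time and the same map $L_v$. A *packet* is a class of twins, and its *weight* is the sum of their signs.

Since $\beta$ is irrational, a packet contains at most one visit of each type. The twin relation is invariant under shifting all indices $l$ by $1$. We can therefore label the packets as $(i,l)$, with $l\in\mathbb Z$ and $i$ in a set of representative types, and the weight $m_i$ depends only on $i$.

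By (4), $\sum m_i\lambda_i\ne0$. Relabel the types so that **type 1 has the greatest speed among the types of nonzero weight**. In this section the letter $v$ denotes a packet.

If $(i,l)$ and $(i',l')$ have the same time, then $l-l'$ is determined by $i$ and $i'$. In particular it is bounded.

### The target

We shall make the phase follow the graph of
$$\gamma(s)=\alpha s+\pi(s),\qquad0\le s\le1.$$
Here $\alpha\in[2,3]$, and $\pi$ is a polynomial of degree at most $2$ with coefficients in $[-\zeta,\zeta]$, where $0<\zeta\le\frac1{10}$. Define the *position* of $v=(i,l)$ to be
$$u_v=L_v^{-1}(\gamma(s_v))=\frac{l-d_i+\gamma(s_v)-\Delta s_v}{\lambda_i}=\frac l{\lambda_i}+O(1).\tag{8}$$

**Lemma 8.** One can choose $\alpha$, $\zeta$ and $\kappa\in(0,1)$ so that the following hold for every such $\pi$.

(a) If $v$ has type 1 and $v'\ne v$ has speed $\lambda_1$, then $|u_v-u_{v'}|\ge\kappa$.

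(b) If $v,\tilde v$ have type 1, and $v'\ne v''$ have equal times and equal speeds, then $|(u_{v'}-u_{v''})-(u_v-u_{\tilde v})|\ge2\kappa$.

*Proof.* For $\pi=0$, the expressions inside the absolute values are affine functions of $\alpha$. In (b), $u_{v'}-u_{v''}$ is a nonzero constant from a finite set.

For two packets with given types and a given difference of indices, the difference of times takes at most two values. By (8), only finitely many distinct functions among ours take a value in $[-1,1]$ on $[2,3]$.

None of the functions vanishes identically. In (a), that would force $v$ and $v'$ to have the same time and the same affine map. In (b), the slope is nonzero unless $v=\tilde v$, and in that case the function is a nonzero constant.

Choose $\alpha$ outside the finitely many roots. Adding $\pi$ changes all the expressions by $O(\zeta)$, so small $\zeta$ and $\kappa$ work. ∎

Fix these choices. Implied constants below may depend on them and on the data of §4. They do not depend on $\pi$, or on the parameters $M$ and $\Gamma$ introduced next.

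Let $M$ be a large denominator of a convergent of $\beta$. Any $M$ consecutive terms of a progression $x+l\beta$ lie within $1/M$ of the $M$ distinct points of a coset of $\frac1M\mathbb Z/\mathbb Z$. Hence:

**(E)** Any $M$ consecutive terms leave gaps of length at most $3/M$. Among $O(M)$ consecutive terms, $O(M\epsilon+1)$ lie in any given arc of length $\epsilon$.

The *climbers* are the packets $(1,l)$ with $M^2<l\le M^2+M$. Call a packet *near* if its position is at distance less than $\kappa$ from the position of some climber. In particular, climbers are near. For large $M$:

**(S)** Distinct near packets have distinct times.

For packets of equal speed this follows from Lemma 8(b). For different speeds, note that a near packet $(i,l)$ has $l=(\lambda_i/\lambda_1)M^2+O(M)$, whereas packets with equal times have a bounded difference of indices.

### The random choice

Fix $\Gamma>0$. A *conflict* is a pair $(v,v')$ in which $v$ is a climber, $\lambda_{v'}<\lambda_1$, and $|u_v-u_{v'}|\le\Gamma/M$. We do not try to exclude conflicts, only chains of two of them.

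**Lemma 9.** Choose the three coefficients of $\pi$ independently and uniformly in $[-\zeta,\zeta]$. With probability tending to $1$ as $M\to\infty$, there are no conflicts $(v,v')$ and $(\tilde v,v'')$, equal or distinct, with $|s_{v'}-s_{\tilde v}|\le3/M$.

*Proof.* Call $(v,v')$ a *candidate* if $v$ is a climber, $\lambda_{v'}<\lambda_1$, and $|u_v-u_{v'}|\le1$ for some $\pi$. For $M\geq\Gamma$, every conflict is a candidate.

For a candidate write $v=(1,l)$, $v'=(i,l')$ and $A=\lambda_1/\lambda_i>1$. By (8), $l'=l/A+O(1)$. So there are $O(M)$ candidates, and each packet belongs to $O(1)$ of them. Also
$$\lambda_1(u_v-u_{v'})=\pi(s_v)-A\,\pi(s_{v'})+(\text{a term independent of }\pi).\tag{9}$$
Varying the constant coefficient of $\pi$ shows that a given candidate is a conflict with probability $O(\Gamma/M)$.

Fix $\epsilon>0$. For candidates with a given $i$, the integer $l'-l=(1/A-1)l+O(1)$ ranges over an interval of length $O(M)$ and takes each value $O(1)$ times. Moreover $s_{v'}-s_v\equiv\mathrm{const}+(l'-l)\beta$. By (E), only $O(M\epsilon+1)$ candidates have $|s_v-s_{v'}|<\epsilon$. The probability that one of them is a conflict is $O(\Gamma\epsilon+\Gamma/M)$.

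Now consider pairs of candidates $(v,v')$, $(\tilde v,v'')$ with $|s_v-s_{v'}|\ge\epsilon$ and $|s_{v'}-s_{\tilde v}|\le3/M$. By (E), there are $O(M)$ such pairs. By (9), the two conflict conditions confine the values of the linear functionals
$$\pi\mapsto\pi(s)-A\pi(s'),\qquad\pi\mapsto\pi(\tilde s)-A'\pi(s'')$$
to intervals of length $O(\Gamma/M)$. Here $s,s',\tilde s,s''$ are the four times, and $A,A'>1$ belong to a fixed finite set.

These functionals are linearly independent when $\tilde s=s'\ne s$. Indeed, evaluations at up to three distinct points are independent on polynomials of degree at most $2$. So dependence would force $s''=s$ and $AA'=1$, which is impossible.

By compactness, their Gram determinant is bounded away from zero when $|s-s'|\ge\epsilon$ and $|\tilde s-s'|$ is small enough. For large $M$, both conflicts therefore occur with probability at most $C_\epsilon\Gamma^2/M^2$, where $C_\epsilon$ is independent of $M$.

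The total probability of failure is $O(\Gamma\epsilon+\Gamma/M+C_\epsilon\Gamma^2/M)$. Let $M\to\infty$, and then let $\epsilon\to0$. ∎

### Choosing the phases

Take $M$ large and $\pi$ as in Lemma 9. List the climbers as $v_1,\dots,v_M$, with times $\sigma_1<\dots<\sigma_M$. Put $\sigma_0=0$ and $\sigma_{M+1}=1$. The *cells* $[\sigma_j,\sigma_{j+1}]$, for $0\le j\le M$, have length at most $3/M$.

We choose a phase $e_j$ for each cell. For $1\le j\le M$, let $I_j$ denote the closed interval with endpoints $L_{v_j}^{-1}(e_{j-1})$ and $L_{v_j}^{-1}(e_j)$.

Call a cell *special* if it contains $s_{v'}$ for some conflict $(v,v')$. For each nonspecial cell, set $e_j=\gamma(\sigma_j)$. If the climber $v_k$ belongs to a conflict, then by Lemma 9 neither cell adjacent to $\sigma_k$ is special. So $I_k$ is already defined, and it has length $O(1/M)$.

For a special cell, choose $e_j$ outside the intervals $L_{v'}(I_k)$, where $(v_k,v')$ ranges over the conflicts with $s_{v'}$ in that cell. By (E) there are $O(1)$ candidates with $s_{v'}$ in the cell, and each excluded interval has length $O(1/M)$. We can therefore take $e_j=\gamma(\sigma_j)+O(1/M)$.

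It follows that there is a constant $C_0$, **independent of $\Gamma$**, such that
$$|L_v^{-1}(e_j)-u_v|\le C_0/M\qquad\text{whenever }s_v\in[\sigma_j,\sigma_{j+1}].\tag{10}$$
We now fix $\Gamma=2C_0$. By (10), $I_j$ lies within $C_0/M$ of $u_{v_j}$. By Lemma 8(a), the intervals $I_j$ are disjoint for large $M$.

Let $v'$ be a packet of nonzero weight that is not a climber, and let $s_{v'}\in[\sigma_j,\sigma_{j+1}]$. Then
$$L_{v'}^{-1}(e_j)\notin I_1\cup\dots\cup I_M.\tag{11}$$
Indeed, suppose this point lies in $I_k$. By (10), $|u_{v'}-u_{v_k}|\le\Gamma/M<\kappa$. Lemma 8(a) and the maximality of $\lambda_1$ then give $\lambda_{v'}<\lambda_1$. So $(v_k,v')$ is a conflict, contrary to the choice of $e_j$.

### The homeomorphism

The points in (11) form a locally finite set. Choose disjoint open intervals $I_j'\supset I_j$ that avoid this set and lie within $2C_0/M$ of $u_{v_j}$. Since $m_1\ne0$, there is an increasing homeomorphism $\psi$, equal to the identity outside $\bigcup I_j'$, such that
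$$\psi^{m_1}\bigl(L_{v_j}^{-1}(e_{j-1})\bigr)=L_{v_j}^{-1}(e_j)\qquad(1\le j\le M).$$
For example, on each $I_j'$ take a suitable time map of a flow that is transitive on $I_j'$.

Take $E=[-2,5]$. Start at $e_0$ and apply the maps attached to the visits in the order $\prec$. We check by induction that the phase between times in the $j$th cell is $e_j$.

Consider all visits with a given time $s$. By induction, the incoming phase is $\gamma(s)+O(1/M)$. By (S), at most one packet $v$ at this time is near. Its visits apply powers of $L_v\psi L_v^{-1}$, and all such powers move points by $O(1/M)$. The visits of the other packets at time $s$ fix every phase of the form $\gamma(s)+O(1/M)$, because those packets are not near.

So, however the visits at time $s$ are interleaved, their total effect is $L_v\psi^{m}L_v^{-1}$, where $m$ is the weight of the near packet. If there is no near packet, they have no effect. If $v=v_j$, the phase changes from $e_{j-1}$ to $e_j$. If $v$ is not a climber, the phase is unchanged, either because $m=0$ or by (11).

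We obtain a run in the interior of $E$ with gain
$$e_M-e_0=\gamma(1)-\gamma(0)+O(1/M)\ge2-2\zeta-O(1/M)>1 .$$
This proves the Claim. Proposition 6 follows, and with it Theorems 1, 2, 3 and 5. ∎

## 7. Proof of Theorem 4

We use the following case of the Calegari–Walker formula ([CW, §3.2]; see also [C, Proposition 2.2]). Consider a bi-infinite periodic string with $Q$ letters $X$ and $N$ letters $Y$ per period. Let $a$ move a position to the second $X$ on its right, counting the starting letter if it is an $X$. Let $b$ act in the same way with $Y$. For positive $w$, the number $R(w,1/Q,1/N)$ is the maximum, over all such strings, of the translation number of $w$ measured in periods.

Fix integers $N>q\ge2$ and $M\ge1$. Put $d=N-q$ and choose $Q>Nd$. Define
$$u=b^{q-1}a^{d},\qquad v=ba^{Q-1},\qquad w=u^Mv^{2N-1}.$$
We show that
$$R(w,1/Q,1/N)=M+2N+1-\frac1q.\tag{12}$$

Number the $Y$'s consecutively by $\mathbb Z$. Let *gap $j$* consist of the $X$'s between the $j$th and the $(j+1)$st $Y$. Since $Q>Nd$, we may choose the numbering so that gap $0$ has at least $d+1$ letters.

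The words $u$ and $v$ act on the $Y$'s as nondecreasing maps of $\mathbb Z$ that commute with $j\mapsto j+N$. They have the following descriptions.

* $u(j)=g+q$, where gap $g$ contains the $(d+1)$st $X$ after the $j$th $Y$. In particular, $u(0)=q$.
* $v(j)\le j+N+1$, with equality exactly when gap $j-1$ is nonempty.

**Strings with an empty gap.** Here $v(j_0)\le j_0+N$ for some $j_0$, so $v^{2N-1}(j_0)\le j_0+(2N-1)N$. Since $u(0)\le N$, we have $u^M(j)\le j+(M+1)N$ for all $j$. Hence $w(j_0)\le j_0+(M+2N)N$, and $w$ has translation number at most $M+2N$.

**Strings with no empty gap.** Here $v^{2N-1}(j)=j-1+(2N+1)N$. Define a nondecreasing idempotent map $f$, commuting with $j\mapsto j+N$, by
$$f(j)=-d\quad(-d\le j\le0),\qquad f(j)=j\quad(1\le j\le q-1).$$
We have $u(j)\le j+N$ for all $j$, and $u(j)\le u(0)=N-d$ for $j\le0$. Thus $u\le f+N$. Equality holds for the string in which every gap $j\not\equiv0\pmod N$ contains exactly one $X$. Therefore
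$$w(j)\le f(j-1)+(M+2N+1)N,$$
with equality for that string.

The map $j\mapsto f(j-1)$ has the orbit $q\mapsto q-1\mapsto\dots\mapsto1\mapsto q-N$. This orbit moves back one period in $q$ steps, which proves (12).

The word $w$ has $m=M+2N-1$, and
$$h_a(w)=Md+(2N-1)(Q-1),\qquad h_b(w)=M(q-1)+2N-1 .$$
For $(q,N,Q,M)=(2,3,12,28)$ we get $R=69/2$ and $h_w=83/12+11=215/12$. This is the stated example.

In general, as $M\to\infty$,
$$\frac{R(w,1/Q,1/N)-h_w(1/Q,1/N)}{m}\longrightarrow1-\frac dQ-\frac{q-1}N .$$
The limit exceeds $1-q/N$, which is greater than $1-\epsilon$ for large $N$. ∎
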